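\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mod}{{\rm Mod}(S)}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\PH}{\mathbb{P}H}

\begin{document}
\title{Sharp asymptotics for the homology of closed geodesics of a given type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO$ be the mapping class group orbit of a homologically nontrivial closed geodesic on a closed negatively curved surface, for example the set of nonseparating simple closed geodesics. We prove a local limit theorem for the norm of the homology class of a curve in $\cO$ of length at most $L$. We also find exact asymptotics for all positive moments of this norm, and for the number of curves whose norm exceeds $L^\alpha$, for every $\alpha$ between the typical exponent and $1$.
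\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$ and put $h=6g-6$. A \emph{curve} is a primitive free homotopy class of oriented closed curves on $S$. The orbits of the \emph{mapping class group} $\Mod$ on curves are called \emph{types}. For instance, the nonseparating simple curves form one type.

A \emph{length function} is a continuous homogeneous function $\ell$ on the space of geodesic currents which is positive away from $0$. Length in a negatively curved Riemannian metric is an example \cite{Bo88,O90}. For a type $\cO$ let
\[\cO(L)=\{\gamma\in\cO\mid \ell(\gamma)\leq L\}.\]
By work of Mirzakhani \cite{M08,M16} and of Erlandsson and Souto \cite{ES22}, the cardinality of $\cO(L)$ is asymptotic to a multiple of $L^h$.

A curve $\gamma$ has a class $[\gamma]$ in $H=H_1(S,\R)$, and we study how these classes are distributed over $\cO(L)$. For the set of \emph{all} closed geodesics of length at most $L$, the corresponding problem is well understood. There are asymptotics for a fixed class \cite{PS87,L89a}, a local limit theorem at the typical scale $\sqrt L$ \cite{S04}, and sharp large deviation asymptotics \cite{BL98}.

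A single type is too sparse to be seen by these results. For a fixed type, Arana-Herrera and Honaryar \cite{AHH} proved a law of large numbers and a central limit theorem for the size of $[\gamma]$. Related limit theorems for the Kontsevich--Zorich cocycle are due to Al-Saqban and Forni \cite{AF22} and to Arana-Herrera and Forni \cite{AHF24}. Here the Gaussian variable is the logarithm of the norm. A central limit theorem therefore gives neither an asymptotic for the number of curves with norm between $X$ and $2X$ nor the order of growth of any moment.

Our goal is to solve these problems. From now on $\cO$ is a type whose curves are not null-homologous, $\ell$ is a length function, and $N$ is a nonzero seminorm on $H$. For example, $N$ may be the absolute value of the algebraic intersection number with a fixed nonzero class.

\begin{theo}\label{moments}
There is a real analytic function $\beta:[0,\infty)\to\R$, depending only on $g$, with $\beta(0)=h$, $\beta'(0)>0$, $\beta''>0$ and
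\[h-1+z<\beta(z)<h+z\quad\text{for } z>0,\]
which has the following property. For all $\cO,\ell,N$ and every $z>0$ there is $c_z>0$ such that
\[\sum_{\gamma\in\cO(L)}N([\gamma])^z\sim c_zL^{\beta(z)}\qquad (L\to\infty).\]
\end{theo}

Thus the mean square of the algebraic intersection number of a nonseparating simple closed geodesic with a fixed class grows like a power of $L$ whose exponent lies strictly between $1$ and $2$.

Put $\lambda=\beta'(0)$. By Theorem \ref{moments}, $\beta'$ maps $[0,\infty)$ bijectively onto $[\lambda,1)$. Our second result is the local limit theorem.

\begin{theo}\label{local}
If $N$ is a norm and $K>1$, then the proportion of curves $\gamma\in\cO(L)$ with $X\leq N([\gamma])\leq KX$ equals
\[\frac{\log K}{\sqrt{2\pi\beta''(0)\log L}}
\exp\Bigl(-\frac{(\log X-\lambda\log L)^2}{2\beta''(0)\log L}\Bigr)
+o\Bigl(\frac1{\sqrt{\log L}}\Bigr),\]
uniformly in $X>0$.
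\end{theo}

Summation over windows gives back a law of large numbers and a central limit theorem as in \cite{AHH}. We do not use the results of that paper. The typical norm is $L^{\lambda+o(1)}$, and no norm exceeds a constant times $L$. The third result covers all exponents in between.

\begin{theo}\label{deviations}
Let $\lambda<\alpha<1$ and let $z>0$ be the solution of $\beta'(z)=\alpha$. Then
\[\#\{\gamma\in\cO(L)\mid N([\gamma])\geq L^\alpha\}\sim
\frac{c_z}{z\sqrt{2\pi\beta''(z)}}\,
\frac{L^{\beta(z)-z\alpha}}{\sqrt{\log L}}.\]
\end{theo}

To our knowledge, the three theorems are new already for simple closed geodesics on a hyperbolic surface. We do not obtain asymptotics for exponents $\alpha<\lambda$, nor for the number of curves in a single homology class, which is studied in \cite{P26}.

\medskip\noindent
{\bf Organization of the article and outline of the proofs.}
Section \ref{sec:tracks} contains what we need about train tracks.

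In Section \ref{sec:symbolic} we write each curve carried by a suitable train track as a word in a countable alphabet of mapping classes, applied to a curve from an exceptional set. Two devices come from Hamenst\"adt's coding of the Teichm\"uller flow \cite{H11}: the restriction to a minimal class of combinatorial types, and the use of tight splitting sequences to obtain uniform contraction. For any prescribed $\delta<1$, the letters and the exceptional curves have growth exponent at most $h-\delta$. Estimates of this kind for Rauzy induction are due to Kerckhoff \cite{K85}, Avila, Gou\"ezel and Yoccoz \cite{AGY06}, and Avila and Resende \cite{AR12}. The freedom to choose the order of the splits allows a short proof here.

In Section \ref{sec:transfer} we use Dehn twists to show that the $z$-th moment has exponent larger than $h-1+z$. Hence single letters and exceptional curves contribute a smaller exponent, however large $z$ is. We then study transfer operators on the product of a train track chart with the projective space of $H$, following the approach of Le Page and Guivarc'h \cite{LP82,GL16}.

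Section \ref{sec:counting} turns the spectral information into counting results. This step is in the tradition of Lalley \cite{L89b} and of Baladi and Vall\'ee \cite{BV05}.

\section{Train tracks and curves}\label{sec:tracks}

This section fixes notation, constructs a Zariski dense semigroup of mapping classes, and compares curves of a given type with their weights on a train track.

We fix a euclidean norm $\Vert\cdot\Vert$ on $H$ and write $u_*$ for the action of $u\in\Mod$ on $H$. The letters $c,C$ denote positive constants which may change from line to line, and $\asymp$ means equality up to such constants. We use two standard facts about the sphere $\PML$ of projective measured laminations \cite{FLP79,MP89}. Any proper closed subset can be moved by $\Mod$ into any nonempty open set. Separating simple closed curves are dense, and so are minimal laminations whose complementary regions are ideal triangles.

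\subsection{Splitting}

By a \emph{track} we mean an isotopy class of generic, maximal, birecurrent train tracks. For the facts recalled here see \cite{PH92}. Tracks have $p=18g-18$ branches and form finitely many $\Mod$-orbits. The transverse measures on a track $\tau$ form a rational polyhedral cone $V(\tau)$ of dimension $h$, which we view as a set of measured laminations. The set $V^\circ(\tau)$ of positive measures is open in the space of measured laminations, and coordinate changes between such cones are piecewise linear. The span of $V(\tau)$ carries Thurston's symplectic form and hence a Lebesgue measure. We write $x_\tau(b)$ or $x(b)$ for the weight of a branch $b$, and $|x|_\tau$ or $|x|$ for the total weight.

Let $e$ be a large branch. Let $b_1,b_2$ be the upper and lower half-branch at its left end, and let $b_3,b_4$ be those at its right end. One of the two \emph{splits} at $e$ prolongs $b_2$ and $b_3$ along $e$ and replaces $e$ by a diagonal from $b_1$ to $b_4$. It carries the measures with $x(b_1)\geq x(b_3)$, and the diagonal has weight $x(b_1)-x(b_3)$. The other split is symmetric.

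The recurrent ones among the two splits are tracks, called \emph{children} of $\tau$. Their cones cover $V(\tau)$ and have disjoint interiors. The coordinate change is linear and symplectic, and it identifies the integral points. We call the diagonal $e$ again, so a split does not increase the weight of $e$ and changes no other weight. A \emph{descendant} of $\tau$ is obtained by passing to a child finitely many times.

A \emph{length vector} assigns a number $q(b)\geq1$ to each branch. It defines the linear function $q(x)=\sum_bq(b)x(b)$. In the above split we add $q(e)$ to $q(b_2)$ and to $q(b_3)$. This preserves $q(x)$, raises $\sum_bq(b)$ by at least $2$, and raises each length by at most $2q(e)$. We write $M(\sigma)$ for the largest length of a branch of a descendant $\sigma$.

If $q\equiv1$ on $\tau$, then a branch $b$ of $\sigma$ is mapped by the carrying map to an edge path of length $q(b)$. Since tracks fill $S$, for any length vector we get
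\begin{equation}\label{hombound}
\Vert u_*\Vert\leq CM(\sigma)\quad\text{if }\sigma=u\tau'\text{ is a descendant of }\tau,
\end{equation}
where $C$ only depends on $\tau$ and $\tau'$.

\begin{lemma}\label{common}
If $V^\circ(\sigma)$ meets $V^\circ(\tau)$, then $\sigma$ and $\tau$ have a common descendant. Every nonempty open cone $U\subset V(\tau)$ contains $V(\sigma)\setminus\{0\}$ for some descendant $\sigma$ of $\tau$.
\end{lemma}
\begin{proof}
Two positively measured train tracks which define the same minimal maximal lamination can be split to a common train track (Theorems 2.8.5 and 2.3.1 of \cite{PH92}, see also Section 3 of \cite{A11}). This gives the first claim. For the second, apply the first to $\tau$ and a track $u\tau$ with $uV(\tau)\setminus\{0\}\subset U$.
\end{proof}

We also use the standard tracks of a pants decomposition, whose cones are described by Dehn--Thurston coordinates (Sections 2.6 and 2.7 of \cite{PH92}). They provide, for every simple closed curve $d$, a track $\sigma_d$ carrying $d$ and a branch $b_d$ such that $x(b_d)$ is the intersection number $\iota(d,x)$ and one of the two Dehn twists about $d$ acts by
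\begin{equation}\label{twist}
T_dx=x+x(b_d)\,d\qquad(x\in V(\sigma_d)).
\end{equation}
If $d$ is nonseparating, we can arrange that $x(b_d)=0$ defines a face of codimension one. Namely, include in the pants decomposition the boundary $d'$ of a one-holed torus containing $d$, and take a standard track on which $\iota(d',x)\geq2\iota(d,x)$.

\subsection{A Zariski dense semigroup}

As in Lemma 3.4 of \cite{H11}, choose a minimal nonempty set of $\Mod$-orbits of tracks which is closed under passing to children. Let $\tau_1,\dots,\tau_m$ represent these orbits. Write $V_i=V(\tau_i)$ and
\[\Gamma_{ij}=\{u\in\Mod\mid u\tau_j\text{ is a descendant of }\tau_i\}.\]
By minimality these sets are nonempty. We have $\Gamma_{ij}\Gamma_{jl}\subset\Gamma_{il}$, and $u\in\Gamma_{ij}$ maps $V_j$ into $V_i$ by a linear symplectic map. If $W$ is the span of $V_1$, then $u\mapsto(u,u_*)$ maps $\Gamma_{11}$ to
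\[G=\Sp(W)\times\Sp(H).\]

\begin{proposition}\label{zariski}
The image of $\Gamma_{11}$ is Zariski dense in $G$.
\end{proposition}
\begin{proof}
The Zariski closure $G'$ of this semigroup is a group. Suppose that $f\in\Mod$ maps a nonempty open cone $U\subset V_1$ into $V_1$ by a linear map $A$. We claim that $(A,f_*)\in G'$.

Choose a descendant $\sigma$ of $\tau_1$ with $V(\sigma)\setminus\{0\}\subset U$. The tracks $f\sigma$ and $\tau_1$ have a common descendant, and after further splits we may take it to be $u'\tau_1$ with $u'\in\Gamma_{11}$. Put $u=f^{-1}u'$. Then $u\tau_1$ is a descendant of $\sigma$, so $u\in\Gamma_{11}$. On $uV_1$, and hence on $W$, we have $A=u'u^{-1}$. This proves the claim.

Let $d\in V_1^\circ$ be a simple closed curve. Since coordinate changes are piecewise linear, there is a convex cone of dimension $h$ in $V(\sigma_d)\cap V_1$ which contains $d$ and on which the coordinate change is linear. By (\ref{twist}), $T_d$ maps this cone into itself by $x\mapsto x+l(x)d$ for a linear form $l\neq0$. By the claim this map is symplectic, so it is a transvection in the direction $d$.

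If $d$ is separating, then $(T_d)_*=1$. Such curves are projectively dense in $V_1$, so $G'$ contains $(A,1)$ for every symplectic transvection $A$. Thus $G'\supset\Sp(W)\times1$. Finally, every primitive integral class is represented by a simple curve in $V_1^\circ$: twist any simple representative many times about a separating curve in $V_1^\circ$ which crosses it. Hence the projection of $G'$ to $\Sp(H)$ contains $\Sp(2g,\mathbb Z)$, and $G'=G$.
\end{proof}

\subsection{Curves carried by a track}

In the universal cover, the trainpaths of a track are uniform quasi-geodesics. Two of them which separate do not meet again, and a biinfinite one is determined by its endpoints (Sections 1.1 and 1.5 of \cite{PH92}). So a curve $\gamma$ is represented by at most one closed trainpath on $\tau$. If there is one, then $\gamma$ is \emph{carried} by $\tau$, and it has an integral weight $x(\gamma)\in V(\tau)$. Put $|\gamma|=|x(\gamma)|$ and note that $|\gamma|\asymp\ell(\gamma)$.

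Let $k$ be the self-intersection number of the curves in $\cO$. Let $\cO(\tau)$ be the set of curves in $\cO$ which are carried by $\tau$ with positive weights. The next two lemmas are versions of results of Erlandsson and Souto \cite{ES22}.

\begin{lemma}\label{weights}
Let $\gamma\in\cO$ be carried by $\tau$.
\begin{enumerate}
\item If $x(\gamma)$ lies in the cone of a descendant $\sigma$ and all its weights on $\sigma$ exceed $k$, then $\gamma$ is carried by $\sigma$.
\item The number of curves in $\cO$ with weight $x(\gamma)$ is bounded in terms of $g$ and $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Weights do not increase under splitting, so it suffices to treat one split whose diagonal has weight larger than $k$. Let $n_{14}$ and $n_{23}$ count the passages of $\gamma$ through $e$ between $b_1,b_4$ and between $b_2,b_3$. Each pair consisting of one passage of either kind gives a different self-intersection, so $n_{14}n_{23}\leq k$. As $n_{14}-n_{23}=x(b_1)-x(b_3)>k$, we get $n_{23}=0$. Thus the split carries $\gamma$.

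(2) Consider the passages of $\gamma$ and $\gamma^{-1}$ through an oriented branch $b$. There are $x(b)$ of them, and their forward trainpaths are distinct. Order them from left to right according to the way these paths first separate. The successor map on passages determines $\gamma$ up to orientation. Where a branch forks, this map is determined by the weights. Where two branches merge, it is given by a shuffle of two ordered sets.

An inversion of such a shuffle gives two lifts of $\gamma$ which cross. A self-intersection arises from at most two inversions, one at each end of the common segment of the lifts. So each shuffle has at most $2k$ inversions. These only involve the last $2k$ elements of the left set and the first $2k$ elements of the right set, which leaves boundedly many possibilities.
\end{proof}

The space of projective geodesic currents is compact, and $\PML$ is the subset on which the continuous intersection form vanishes \cite{Bo88}. Hence all accumulation points of $\cO$ lie in $\PML$.

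\begin{lemma}\label{chart}
Let $\tau$ be a track.
\begin{enumerate}
\item If $\gamma_n\in\cO(\tau)$ are distinct and $x(\gamma_n)/|\gamma_n|\to x$, then $\gamma_n/|\gamma_n|\to x$ as currents.
\item There is an open set $U$ of projective currents such that finitely many translates of $U$ cover $\PML$, and all but finitely many curves in $\cO\cap U$ belong to $\cO(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The currents supported on geodesics which follow trainpaths of $\tau$ form a closed cone. On this cone the weights are continuous, and the total weight is positive away from $0$. So the sequence in (1) is relatively compact, and each of its limit points is a measured lamination carried by $\tau$ with weights $x$.

For (2), take $x\in V^\circ(\tau)$ whose complementary regions are ideal triangles. It suffices to show that distinct curves $\gamma_n\in\cO$ which converge projectively to $x$ eventually lie in $\cO(\tau)$. Represent them by hyperbolic geodesics. A limit geodesic which is not a leaf of $x$ crosses $x$. Then an arc of $\gamma_n$ of bounded length would cross $\gamma_n$ at least $c\,\ell(\gamma_n)$ times, which is impossible. So $\gamma_n$ is eventually $C^1$-close to the support of $x$. It lies in a fibred neighborhood of $\tau$, transverse to the ties, and hence is carried by $\tau$. Its weights are eventually positive by continuity.
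\end{proof}

\section{A symbolic system for curves}\label{sec:symbolic}

The aim of this section is to construct the alphabet. It consists of countable sets $\cA_{ij}\subset\Gamma_{ij}$ of \emph{letters}, regarded as disjoint. A \emph{word} of length $n$ is a sequence $w=a_1\cdots a_n$ with $a_t\in\cA_{i_{t-1}i_t}$. It maps $V_{i_n}$ linearly into $V_{i_0}$. Put
\[P_i=\{x\in V_i\mid |x|=1\},\qquad |w|=\max_{x\in P_{i_n}}|wx|,\qquad \bar wx=wx/|wx|.\]
Write $\cO_i=\cO(\tau_i)$. The \emph{exceptional curves} are the elements of
\[\cR_i=\cO_i\setminus\bigcup_j\bigcup_{a\in\cA_{ij}}a\cO_j.\]

\begin{proposition}\label{alphabet}
For every $\delta\in(0,1)$ there is an alphabet, independent of $\cO$, with the following properties.
\begin{enumerate}
\item For each $i$, the cones $aV_j^\circ$ with $j\leq m$ and $a\in\cA_{ij}$ are disjoint and cover almost all of $V_i$.
\item There is $\theta<1$ such that for every word $w$ of length $n$ we have $|wx|\asymp|w||x|$, and $\bar w$ is $C\theta^n$-Lipschitz. Moreover $|w|\geq c\,\theta^{-n/2}$ and $\Vert w_*^{\pm1}\Vert\leq C|w|$.
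\item $\sum_a|a|^{-h+\delta}<\infty$.
\item For all $i,j$, the maps $a_*$ with $a\in\cA_{ij}$ span ${\rm End}(H)$. The semigroup generated by $\cA_{11}$ is Zariski dense in $G$.
\item For every type, $\#\{\gamma\in\cR_i\mid|\gamma|\leq L\}=O(L^{h-\delta})$.
\end{enumerate}
\end{proposition}

By (2) we have $|ww'|\asymp|w||w'|$. By (1) and (2), every $\gamma\in\cO_i$ can be written uniquely as
\begin{equation}\label{decomposition}
\gamma=w\gamma'
\end{equation}
where $w$ is a possibly empty word from some $V_j$ to $V_i$ and $\gamma'\in\cR_j$.

\subsection{Stopping rules}

Given a track $\tau$ with a length vector $q$, let $\bP$ be the probability measure on $V(\tau)$ with density proportional to $\exp(-q(x))$. Conditioning on the cone of a descendant gives the measure attached to that descendant.

A \emph{rule} prescribes, for every $(\tau,q)$ and at every stage, either a large branch to be split or the decision to stop. Almost every $x$ then selects a sequence of children, and we require this sequence to be finite almost surely. If $\sigma$ is the final track, we call $M(\sigma)/M(\tau)$ the \emph{gain}. The rule has \emph{order $\delta$} if the $\delta$-th moment of the gain is bounded independently of $(\tau,q)$.

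\begin{lemma}\label{key}
Let $b$ be a branch and $R>0$. Consider descendants of $\tau$ whose cones have disjoint interiors, which are reached without splitting $b$, and on which $x(b)\leq q(x)/R$. The union of their cones has probability at most $CM(\tau)/R$.
\end{lemma}
\begin{proof}
By homogeneity, the mean of $q(x)$ on any cone is $h$. So $x(b)\leq2h/R$ on at least half of the union. It remains to show that $\bP(x(b)<\eta)\leq C\eta M(\tau)$ for $\eta>0$.

Choose $x_0\in V(\tau)$ with $x_0(b)=1$ and $|x_0|\leq C$. The translates of $\{x(b)<\eta\}$ by $n\eta x_0$ for integers $0\leq n\leq1/(\eta M(\tau))$ are disjoint subsets of $V(\tau)$. These translations change the density by a bounded factor, and the estimate follows.
\end{proof}

\begin{lemma}\label{balance}
Let $R\geq M(\tau)$, and split large branches of length at most $R$ as long as there are any. Almost surely this ends at a track $\sigma$. We have $R|x|_\sigma\leq p\,q(x)$ on $V(\sigma)$, and
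\[\bP(M(\sigma)>KR)\leq C(\log K)^p/K\qquad(K\geq4).\]
\end{lemma}
\begin{proof}
Call a branch \emph{long} if its length exceeds $R$. A long branch stays long and is never split. When it first becomes long, its length is at most $3R$.

Consider the first stage at which $M>KR$, if there is one. Let $\sigma_1,\dots,\sigma_r$, where $r\leq p$, be the earlier stages at which new long branches appear. Define $n_j$ by $2^{n_j}R\leq M(\sigma_j)<2^{n_j+1}R$ and put $n_{r+1}=\lfloor\log_2K\rfloor$. Then $n_1\leq1$.

If $n_{j+1}\geq2$, then a branch which is long in $\sigma_j$ reaches the length $2^{n_{j+1}}R$ by the next of these stages. By Lemma \ref{key}, the probability of this, given $\sigma_j$, is at most $C2^{n_j-n_{j+1}}$. The same bound is trivial if $n_{j+1}\leq1$. Hence each sequence $(n_j)$ has probability at most $C/K$, and there are at most $C(\log K)^p$ sequences.

Along an infinite splitting sequence $M$ tends to infinity, so the process ends almost surely. At the end all large branches are long. The largest weight of a positive measure is attained on a large branch, which gives the inequality for $q(x)$.
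\end{proof}

Call a splitting sequence with final track $\sigma'$ \emph{$C$-tight} if it contains a track $\sigma$ with
\begin{equation}\label{tight}
C^{-1}|x|_{\sigma'}\leq x_\sigma(b)\leq C|x|_{\sigma'}
\quad\text{for all }x\in V(\sigma')\text{ and all }b.
\end{equation}
This is a variant of the weak tightness of \cite{H11}.

\begin{lemma}\label{rule}
For every $\delta<1$ there are $C>0$ and a rule of order $\delta$ all of whose completed splitting sequences are $C$-tight.
\end{lemma}
\begin{proof}
A concatenation of finitely many rules of a given order has that order. Now suppose a rule has order $\delta'>\delta$ and gain $X$. For large $K$, the integral of $X^\delta$ over $\{X>K\}$ is at most $1/2$. So repeating the rule until one repetition has gain at most $K$ defines a rule of order $\delta$.

Fix $\delta_1\in(\delta,1)$. The rule of Lemma \ref{balance} with $R=2M(\tau)$ has every order less than $1$, and its gain exceeds $2$. Repeating it as above gives a rule ${\bf B}$ of order $\delta_1$ whose final track $\sigma$ satisfies
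\begin{equation}\label{balanced}
q(x)\asymp M(\sigma)|x|_\sigma\qquad(x\in V(\sigma)).
\end{equation}

Let ${\bf C}$ be the rule which repeats ${\bf B}$ until every branch has been split. Let $n_*$ be the number of repetitions, and let $M_n$ be the value of $M$ after $n$ of them. Each interval $[2^jM_0,2^{j+1}M_0)$ contains at most one $M_n$. By (\ref{balanced}) and Lemma \ref{key}, it contains one with $n<n_*$ with probability at most $C2^{-j}$. So $n_*$ is finite almost surely, and
\[\mathbf E\,M_{n_*}^{\delta_1}\leq
\sum_n\mathbf E\bigl(M_{n+1}^{\delta_1};n<n_*\bigr)\leq
C\sum_n\mathbf E\bigl(M_n^{\delta_1};n<n_*\bigr)\leq
CM_0^{\delta_1}\sum_{j\geq0}2^{j(\delta_1-1)}.\]
Thus ${\bf C}$ has order $\delta_1$.

We claim that $p$ applications of ${\bf C}$ to a track $\sigma$ produce a track $\sigma'$ with $V(\sigma')\setminus\{0\}\subset V^\circ(\sigma)$. The analogous fact for Rauzy induction is in \cite{MMY05}. Fix a branch $b_0$ and let $F$ be the face $x_\sigma(b_0)=0$. At each stage let $B$ be the set of branches on which some element of $F$ in the current cone is positive. The set $B$ never grows, and it omits $b_0$.

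If $B$ is not empty, then some branch $b\notin B$ shares a switch with a branch of $B$. By the switch condition, the large half-branch at this switch belongs to $B$. So $b$ is not large. If the next split involves this switch, then it is a split at a branch $e\in B$, and afterwards $b$ shares a switch with the diagonal $e$. Consequently $b$ is not split as long as $B$ is unchanged. Each application of ${\bf C}$ therefore makes $B$ smaller until it is empty. This proves the claim.

Let ${\bf D}$ consist of ${\bf B}$, ending at $\sigma$, followed by $p$ applications of ${\bf C}$, ending at $\sigma'$. It has order $\delta_1$. Suppose its gain is at most $K$. Then (\ref{balanced}) gives the upper bound in (\ref{tight}). The cone $V(\sigma')$ is spanned by integral vectors of bounded total weight, and by the claim their weights on $\sigma$ are at least $1$. This gives the lower bound. Repeating ${\bf D}$ until one repetition has gain at most $K$, with $K$ large, completes the proof.
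\end{proof}

\subsection{The alphabet}

\begin{proof}[Proof of Proposition \ref{alphabet}]
Fix $i$ and put $q\equiv1$ on $\tau_i$. A \emph{partition} is a finite set of tracks obtained from $\{\tau_i\}$ by repeatedly replacing a track with its children at one large branch.

We first choose finitely many letters. Given $j$ and a member $\sigma$ of a partition, Lemma \ref{common} provides a descendant $u_0\tau_j$ of $\sigma$ with $u_0V_j\setminus\{0\}\subset V^\circ(\sigma)$. For any $u\in\Gamma_{jj}$ we can refine the partition so that it contains $u_0u\tau_j$, and declare $u_0u$ a letter. Other members remain, so this can be repeated. By Proposition \ref{zariski}, the set $u_0\Gamma_{jj}$ spans ${\rm End}(H)$. Thus finitely many steps give the first part of (4).

For $i=j=1$, the set $u_0\Gamma_{11}$ is Zariski dense in $G$. Torsion in $\Sp(2g,\mathbb Z)$ has bounded order, so we can choose a letter whose two components have infinite order. From then on, the Lie algebra of the Zariski closure of the semigroup generated by the chosen letters projects nontrivially to both factors. If it is proper, then it is not an ideal, and a new letter outside its normalizer raises its dimension. This gives the second part of (4).

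Apply the rule of Lemma \ref{rule} to all remaining members of the partition. Write each final track as $a\tau_j$ and declare $a$ a letter. Then (1) holds, and after enlarging $C$, the splitting sequences of all letters are $C$-tight.

If $w$ ends with the letter $a$, then $|wx|$ is a linear combination with positive coefficients of the weights in (\ref{tight}). Hence $|wx|\asymp|w||x|$. Evaluation on a positive vector shows $M(w\tau_j)\asymp|w|$. Since $w_*$ is symplectic, (\ref{hombound}) gives $\Vert w_*^{\pm1}\Vert\leq C|w|$.

By (\ref{tight}), $aV_j$ has uniformly bounded diameter in the Hilbert metric of $V_i$. By Birkhoff's theorem all letters contract the Hilbert metrics by a factor $\theta<1$, so $\bar wP_j$ has diameter at most $C\theta^n$. For $x,x_1,x_2\in P_j$, the derivative of $\bar w$ at $x$ in the direction $x_1-x_2$ is
\[\frac{|wx_1|}{|wx|}(\bar wx_1-\bar wx)-\frac{|wx_2|}{|wx|}(\bar wx_2-\bar wx).\]
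This gives the Lipschitz bound. As $w$ preserves volume,
\begin{equation}\label{volume}
\bP(wV_j)\asymp|w|^{-h}.
\end{equation}
So $|w|^{-h}\leq C\theta^{n(h-1)}$, which completes (2). Property (3) follows from (\ref{volume}) and the order of the rule.

For (5), let $L$ be large and interrupt the construction as soon as $M>L$. This gives a partition whose members satisfy $M\leq3L$. Each member is a track $a\tau_j$ or is unfinished. The unfinished cones have total probability $O(L^{-\delta})$.

Let $\sigma$ be unfinished. To each integral $x\in V(\sigma)$ with $|x|_{\tau_i}\leq L$, add all elements of $V(\sigma)$ whose weights on $\sigma$ are less than $1$. The resulting sets are disjoint, have volume at least $c$, and lie in $V(\sigma)\cap\{|x|_{\tau_i}\leq CL\}$. So there are at most $CL^h\bP(V(\sigma))$ such points $x$. The sum over the unfinished tracks is $O(L^{h-\delta})$.

If $\gamma\in\cR_i$ has weight $ax'$ with $x'\in V_j$, then by Lemma \ref{weights}(1) some weight of $x'$ is at most $k$. If also $|\gamma|\leq L$, then $|x'|\leq CL/|a|$. There are $O((L/|a|)^{h-1})$ such integral points $x'$. As $|a|\leq CL$, this is $O((L/|a|)^{h-\delta})$, and by (3) the sum over $a$ is $O(L^{h-\delta})$. Lemma \ref{weights}(2) now gives (5).
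\end{proof}

\section{Transfer operators}\label{sec:transfer}

Fix $z\geq0$. In this section we define $\beta=\beta(z)$ and describe the transfer operators whose parameters have real parts $(\beta,z)$. We repeatedly use the following consequence of compactness. If a finite set $\mathcal U$ of mapping classes spans ${\rm End}(H)$, then
\begin{equation}\label{span}
\max_{u\in\mathcal U}\Vert Au_*v\Vert\geq c\Vert A\Vert\Vert v\Vert
\qquad(A\in{\rm End}(H),\ v\in H).
\end{equation}

\subsection{The critical exponent}

The next lemma adapts the argument of Dal'bo, Otal and Peign\'e \cite{DOP00} that a divergent parabolic subgroup has smaller critical exponent than the ambient group.

\begin{lemma}\label{gap}
There is $s_0>h-1+z$ such that the sum of $\ell(\gamma)^{-s_0}\Vert[\gamma]\Vert^z$ over all nonseparating simple curves diverges.
\end{lemma}
\begin{proof}
Let $d$ be nonseparating and write $\sigma=\sigma_d$, $b=b_d$ and $|x|=|x|_\sigma$. Let $Z(s)$ be the sum of $|\gamma|^{-s}\Vert[\gamma]\Vert^z$ over the nonseparating simple curves in $V(\sigma)$.

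Let $\sigma_1,\sigma_2,\dots$ represent the finitely many orbits of tracks. For each $j$ choose a finite set $\mathcal U_j\subset\Mod$ which spans ${\rm End}(H)$ and whose elements map $V(\sigma)\setminus\{0\}$ into $V^\circ(\sigma_j)$. To obtain it, move $V(\sigma)$ into $V_1$, apply a spanning subset of $\Gamma_{11}$, and move $V_1\setminus\{0\}$ into $V^\circ(\sigma_j)$.

For an integer $R\geq1$, give $b$ the length $R$ and all other branches the length $1$. Since $x(b)=0$ is a face of codimension one, the integral of $\exp(-q)$ over $V(\sigma)$ is at least $c/R$. Apply Lemma \ref{balance} with this $R$. The integral over each final cone is at most $CR^{-h}$. Hence at least $cR^{h-1}$ final tracks $f\sigma_j$ satisfy $M\leq CR$.

Consider such a track, and let $u\in\mathcal U_j$ and $x\in V(\sigma)$. All weights of $x'=fux$ on $f\sigma_j$ are comparable to $|x|$. Thus $q(x')\leq CR|x|$, and $x'_\sigma(b)\geq c|x|$ because splitting does not increase weights. It follows that $|x'|\leq CR|x|$ and $x'_\sigma(b)\asymp|x|$. Put $F=T_d^{n_0R}f$ for a large constant $n_0$. By (\ref{twist}),
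\begin{equation}\label{scale}
|Fux|\asymp R|x|,\qquad (Fux)_\sigma(b)\asymp|x|.
\end{equation}

By (\ref{hombound}) we have $\Vert f_*\Vert\leq CR$. Some vector of a fixed integral basis of $H$ is mapped by $f_*$ to a class with nonzero algebraic intersection with $d$. So $\Vert F_*\Vert\geq R$ if $n_0$ is large. By (\ref{span}), for every $\gamma$ occurring in $Z(s)$ there is $u\in\mathcal U_j$ such that $\gamma'=Fu\gamma$ satisfies $\Vert[\gamma']\Vert\geq cR\Vert[\gamma]\Vert$.

Let $R$ run through the powers of a large integer $K$. By (\ref{scale}), $\gamma'$ determines $R$. It then determines the final track, since $T_d^{-n_0R}\gamma'\in V^\circ(f\sigma_j)$. So it determines $\gamma$ up to boundedly many choices. For $s$ in a bounded interval we conclude that
\[Z(s)\geq c\,Z(s)\sum_{n\geq1}K^{n(h-1+z-s)}.\]
This forces $Z(s)=\infty$ when $s$ is slightly larger than $h-1+z$.
\end{proof}

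Choose $\delta\in(0,1)$ with $h-\delta+z<s_0$, and fix an alphabet as in Proposition \ref{alphabet}. Let $Y$ be the disjoint union of the spaces $Y_j=P_j\times\PH$. We represent points of $\PH$ by unit vectors and use the distance $\Vert v\wedge v'\Vert$ on $\PH$ and the sum of the two distances on $Y_j$. For $y=(x,v)\in Y_j$ and $a\in\cA_{ij}$ put $ay=(\bar ax,a_*v)\in Y_i$. Define
\[\cL_{s,\zeta}f(y)=\sum_i\sum_{a\in\cA_{ij}}|ax|^{-s}\Vert a_*v\Vert^\zeta f(ay).\]

Let $s>h-\delta+z$ be real. Put $\psi(w)=|w|^{-s}\Vert w_*\Vert^z$, and let $Z_n$ be the sum of $\psi(w)$ over all words of length $n$. It is finite by Proposition \ref{alphabet}, and $\psi(ww')\leq C\psi(w)\psi(w')$. Applying (\ref{span}) to the last letter gives
\[cZ_n\leq c'Z_{n-1}\leq\cL_{s,z}^n1\leq CZ_n.\]
Hence $Z_{n+n'}\asymp Z_nZ_{n'}$, and so $Z_n\asymp\kappa(s)^n$ for some $\kappa(s)>0$. The function $\log\kappa$ is convex and therefore continuous. Since $|w|\geq c\,\theta^{-n/2}$, it decreases strictly to $-\infty$.

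\begin{lemma}\label{root}
There is $\beta>h-\delta+z$ with $\kappa(\beta)=1$. If $z=0$ then $\beta=h$.
\end{lemma}
\begin{proof}
For $z=0$ use (\ref{volume}) and Proposition \ref{alphabet}(1). In general it suffices to show $\kappa(s_0)\geq1$. Let $\cO$ be the type of nonseparating simple curves. By (\ref{decomposition}),
\[\sum_{\gamma\in\cO_1}|\gamma|^{-s_0}\Vert[\gamma]\Vert^z\leq
C\sum_n\kappa(s_0)^n\sum_j\sum_{\gamma'\in\cR_j}|\gamma'|^{-s_0+z}.\]
The last sum converges by Proposition \ref{alphabet}(5). The left side diverges by Lemma \ref{gap}, because finitely many translates of $\cO_1$ contain all but finitely many curves of $\cO$.
\end{proof}

From now on, the conclusion of Lemma \ref{root} is all we use about $\delta$. We put $s=\beta$ in the definition of $\psi$ and write
\[\cL=\cL_{\beta,z},\qquad\Phi(w,y)=|wx|^{-\beta}\Vert w_*v\Vert^z.\]
Thus $\cL^n1\asymp Z_n\asymp1$.

\subsection{Quasi-compactness}

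Let $C^\epsilon$ be the space of $\epsilon$-H\"older functions on $Y$, with seminorm $[f]$. On $\PH$, the map $a_*$ is $C|a|^4$-Lipschitz and $\log\Vert a_*v\Vert$ is $C|a|^2$-Lipschitz. So the term of $\cL_{s,\zeta}$ belonging to $a$ has norm $O(|a|^{-\Re s+|\Re\zeta|+4\epsilon})$ on $C^\epsilon$, locally uniformly in $(s,\zeta)$. We always assume $4\epsilon<\beta-(h-\delta+z)$. Then $\cL_{s,\zeta}$ is a holomorphic family of operators on $C^\epsilon$ near the set
\[\Lambda=\{(\beta+i\xi,z+i\eta)\mid\xi,\eta\in\R\}.\]

For $(s,\zeta)\in\Lambda$ we have
\begin{equation}\label{ly}
[\cL^n_{s,\zeta}f]\leq\Theta_n[f]+C_{n,s,\zeta}\sup|f|,
\end{equation}
where
\[\Theta_n=\sup_{y\neq y'}\sum_w\min\{\Phi(w,y),\Phi(w,y')\}
\Bigl(\frac{{\rm dist}(wy,wy')}{{\rm dist}(y,y')}\Bigr)^\epsilon.\]
Here $y,y'$ lie in the same $Y_j$, and $w$ runs through the words of length $n$ defined on $Y_j$.

Suppose that $\Theta_n<1$ for some $n$. Since $\cL^n1\asymp1$, iteration of (\ref{ly}) shows that each of these operators has bounded powers on $C^\epsilon$. By Hennion's theorem \cite{He93}, its essential spectral radius is less than $1$. A limit of Ces\`aro averages of $\cL^n1$ is then a positive function $\varphi\in C^\epsilon$ with $\cL\varphi=\varphi$. It defines a Markov chain on $Y$ which moves from $y$ to $ay$ with probability
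\[\pi(a,y)=\Phi(a,y)\varphi(ay)/\varphi(y).\]

We use the following theorem of Benoist (Theorems 6.36 and 7.4 of \cite{BQ16}). A Zariski dense subsemigroup of a connected semisimple real algebraic group contains loxodromic elements, and their Jordan projections generate a dense subgroup of the Cartan subspace. Call a word in $\cA_{11}$ \emph{loxodromic} if its image in $G$ is. This means that in both factors the eigenvalues have distinct absolute values. Writing $\varrho$ for the spectral radius, we obtain:
\begin{equation}\label{benoist}
\begin{gathered}
\text{the vectors }(\log\varrho(w),\log\varrho(w_*))\text{ with $w$ loxodromic}\\
\text{generate a dense subgroup of }\R^2.
\end{gathered}
\end{equation}

\begin{proposition}\label{contraction}
If $\epsilon$ is sufficiently small, then $\Theta_n<1$ for some $n$.
\end{proposition}
\begin{proof}
The factor $P_j$ contributes at most $C\theta^{n\epsilon}$ to $\Theta_n$. On $\PH$, a word $w$ multiplies the distance between $v$ and $v'$ by a factor
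\begin{equation}\label{ratio}
J(w,v,v')\leq\frac{\Vert\wedge^2w_*\Vert}{\Vert w_*v\Vert\Vert w_*v'\Vert}.
\end{equation}

\emph{Case 1: $z>0$.} We compare two submultiplicative weights, as is done for matrix equilibrium states in \cite{BM18}. Let $2\epsilon\leq z$ and put
\[\psi_1(w)=|w|^{-\beta}\Vert w_*\Vert^{z-2\epsilon}\Vert\wedge^2w_*\Vert^\epsilon.\]
Then $\psi_1\leq\psi$ and $\psi_1(ww')\leq C\psi_1(w)\psi_1(w')$. By (\ref{ratio}), the factor $\PH$ contributes at most $C\sum_w\psi_1(w)$ to $\Theta_n$. So it suffices to rule out that this sum is at least some $c_0>0$ for all $n$.

Let $u$ be a word in $\cA_{11}$ of length $l$, and let $\#_uw$ be the number of its occurrences in $w$. Summing over the position of an occurrence gives
\begin{equation}\label{upper}
\sum_w\psi_1(w)\,\#_uw\leq Cn\psi_1(u),
\end{equation}
with $C$ independent of $u$.

For $y\in Y$, give the words of length $n$ the probabilities $\Phi(w,y)/\cL^n1(y)$, and read them from right to left. Let $X_t$ be the indicator that $u$ occupies the positions $t+2,\dots,t+l+1$. Apply (\ref{span}) to the letter in position $t+1$ and use $\cL^r1\asymp1$ for all $r$. We find that the conditional mean of $X_t$, given the first $t$ letters, is at least $c_1\psi(u)$, with $c_1$ independent of $u$. After subtraction of these conditional means, $X_t$ and $X_{t'}$ are orthogonal for $t'\geq t+l+1$. By Chebyshev's inequality, $\#_uw\geq c_1n\psi(u)/2$ with probability tending to $1$.

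Now sum over one point $x$ in each $P_j$ and over an orthonormal basis of vectors $v$. This shows that the words violating the last inequality have total $\psi$-weight $o(1)$, and hence total $\psi_1$-weight $o(1)$. Comparison with (\ref{upper}) yields $c_0c_1\psi(u)\leq2C\psi_1(u)$ for every $u$. This fails for a high power of a loxodromic word.

\emph{Case 2: $z=0$.} The discussion preceding the proposition applies to functions of $x$ alone. It provides $\varphi$ and the Markov chain, with transition probabilities independent of $v$. Let $w_n$ be the word applied in the first $n$ steps. The probability that $w_n=w$ is comparable to $|w|^{-h}$. So the laws of the sequence of letters for two starting points in the same $Y_j$ are equivalent, with bounded densities.

A stationary distribution for $x$ gives a shift invariant law with the same estimate. Its first return map to the index $1$ is a full shift on a countable alphabet, on which the measure of a cylinder $[ww']$ is comparable to the product of the measures of $[w]$ and $[w']$. In particular it is ergodic. The cocycle $w_*$ is log-integrable by Proposition \ref{alphabet}(3), and so is the induced cocycle.

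By Theorem 7.1 of \cite{AV07}, a locally constant log-integrable symplectic cocycle over such a shift has simple Lyapunov spectrum if its monoid is pinching and twisting. Pinching means that all ratios of consecutive singular values can be made large simultaneously. Twisting means that any isotropic subspace can be made transverse to finitely many given subspaces of complementary dimension. Both follow from Zariski density. So the two largest Lyapunov exponents of $(w_n)_*$ satisfy $\lambda_1>\lambda_2\geq0$.

We claim that every ergodic stationary measure $\nu$ on $Y$ satisfies
\begin{equation}\label{furstenberg}
\int\sum_a\pi(a,y)\log\Vert a_*v\Vert\,d\nu(y)=\lambda_1.
\end{equation}
The argument is that of \cite{FK83}. Denote the left side by $\lambda'\leq\lambda_1$. Let $H_j$ be the space of vectors $v$ such that $\limsup\frac1n\log\Vert(w_n)_*v\Vert\leq\lambda'$ almost surely for the chain started in $P_j$. By the ergodic theorem some $H_j$ is nonzero. We have $a_*H_j\subset H_i$ for $a\in\cA_{ij}$, so $H_i=H$ for all $i$ by Proposition \ref{alphabet}(4). Hence $\lambda'=\lambda_1$.

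The integrand in (\ref{furstenberg}) is continuous, and weak limits of Ces\`aro averages of the distributions of the chain are stationary. Therefore $\frac1n\mathbf E\log\Vert(w_n)_*v\Vert\to\lambda_1$ uniformly in the starting point. By the bounded densities, also $\frac1n\mathbf E\log\Vert\wedge^2(w_n)_*\Vert\to\lambda_1+\lambda_2$ uniformly. By (\ref{ratio}) there is $n$ with $\mathbf E\log J(w_n,v,v')\leq-1$ for all $x$ and $v\neq v'$.

Since $|\log J|\leq4\log(C|w_n|)$ has a uniformly bounded exponential moment, we get $\mathbf EJ^\epsilon\leq1-\epsilon/2$ for small $\epsilon$. The Markov property now gives $\Theta_{rn}\to0$ as $r\to\infty$.
\end{proof}

\subsection{The leading eigenvalue}

Let $Qf=\cL(\varphi f)/\varphi$ be the Markov operator of the chain, and let $\nu$ be a stationary measure. Call a subset of $Y$ \emph{invariant} if it is closed, nonempty, and mapped into itself by all letters. The support of $\nu$ is an example.

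\begin{lemma}\label{spectrum}
The number $1$ is a simple isolated eigenvalue of $\cL$. At every other point of $\Lambda$, the operator $1-\cL_{s,\zeta}$ is invertible.
\end{lemma}
\begin{proof}
A loxodromic word $w$ has an attracting fixed point $y_w=(x_w,v_w)\in Y_1$, with $|wx_w|=\varrho(w)$ and $\Vert w_*v_w\Vert=\varrho(w_*)$. Every invariant set contains $y_w$. Indeed, by Proposition \ref{alphabet}(4) it contains a point $y\in Y_1$ whose second coordinate is not in the repelling hyperplane of $w_*$, and $w^ny\to y_w$.

A real function fixed by $Q$ attains its maximum and its minimum on invariant sets. These sets intersect, so the function is constant. Since $\cL$ has bounded powers, the first claim follows.

If $1-\cL_{\beta+i\xi,z+i\eta}$ is not invertible, then it annihilates some $\varphi f\neq0$. The set where $|f|$ is maximal is invariant, and on this set $|ax|^{-i\xi}\Vert a_*v\Vert^{i\eta}f(ay)=f(y)$ for all letters $a$. Evaluation along the orbit of $y_w$ gives $\eta\log\varrho(w_*)-\xi\log\varrho(w)\in2\pi\mathbb Z$ for all loxodromic $w$. By (\ref{benoist}), $\xi=\eta=0$.
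\end{proof}

Near $(\beta,z)$, the eigenvalue $1$ continues to a holomorphic simple eigenvalue $\kappa(s,\zeta)$. Write $\langle F\rangle=\int\sum_a\pi(a,y)F(a,y)\,d\nu(y)$. At $(\beta,z)$ we have
\[\partial_s\kappa=-\bar r,\qquad \bar r=\langle\log|ax|\rangle,\qquad
\partial_\zeta\kappa=\langle\log\Vert a_*v\Vert\rangle.\]
Here $\bar r>0$ by Proposition \ref{alphabet}(2). So the equation $\kappa(s,\zeta)=1$ has a holomorphic solution $s=\tilde\beta(\zeta)$ with $\tilde\beta(z)=\beta$, which is real for real $\zeta$.

\begin{lemma}\label{variance}
We have $\tilde\beta''(z)>0$. If $z=0$ then also $\tilde\beta'(0)>0$.
\end{lemma}
\begin{proof}
The second claim follows from (\ref{furstenberg}). For the first put $\alpha=\tilde\beta'(z)$, so that $\log\Vert a_*v\Vert-\alpha\log|ax|$ has mean zero. By Lemma \ref{spectrum} there is a real $\chi\in C^\epsilon$ such that
\[F(a,y)=\log\Vert a_*v\Vert-\alpha\log|ax|+\chi(ay)-\chi(y)\]
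satisfies $\sum_a\pi(a,y)F(a,y)=0$ for all $y$.

The operator $\cL_{\beta+\alpha t,z+t}$ is conjugate to $f\mapsto\sum_a\pi(a,y)e^{tF(a,y)}f(ay)$, which maps $1$ to $1+\frac{t^2}2\sum_a\pi F^2+O(t^3)$. Hence
\[\kappa(\beta+\alpha t,z+t)=1+\tfrac{t^2}{2}\langle F^2\rangle+O(t^3),\]
and therefore $\bar r\tilde\beta''(z)=\langle F^2\rangle$. If this vanishes, then $F$ vanishes over the support of $\nu$. This gives $\log\varrho(w_*)=\alpha\log\varrho(w)$ for all loxodromic $w$, contrary to (\ref{benoist}).
\end{proof}

\section{Counting curves}\label{sec:counting}

We first count the curves in $\cO_1$ and then deduce the theorems from the introduction. We keep $z\geq0$ fixed and put
\[\mathcal G(t,r)=\frac1{\sqrt{2\pi\tilde\beta''(z)}}
\exp\Bigl(-\frac{(r-\tilde\beta'(z)t)^2}{2\tilde\beta''(z)t}\Bigr).\]

\subsection{Counting in one chart}

For $\gamma\in\cO_j$ let $x_\gamma=x(\gamma)/|\gamma|$, and let $y_\gamma\in Y_j$ consist of $x_\gamma$ and the line through $[\gamma]$. Put $\omega(\gamma)=|\gamma|^{-\beta}\Vert[\gamma]\Vert^z$.

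\begin{proposition}\label{onechart}
There is a finite measure $\mu$ on $Y_1$, whose projection to $\PH$ is not concentrated on a hyperplane, such that for continuous functions $F$ with compact support and $t\to\infty$,
\begin{gather*}
\sum_{\gamma\in\cO_1}\omega(\gamma)F(\log|\gamma|-t,y_\gamma)=\int F\,du\,d\mu+o(1),\\
\sqrt t\sum_{\gamma\in\cO_1}\omega(\gamma)F(\log|\gamma|-t,\log\Vert[\gamma]\Vert-r,y_\gamma)
=\mathcal G(t,r)\int F\,du\,du'\,d\mu+o(1).
\end{gather*}
The second estimate is uniform in $r\in\R$.
\end{proposition}
\begin{proof}
Let $f\in C^\epsilon$ vanish outside $Y_1$. For $\Re s>\beta$ and $\Re\zeta=z$, the decomposition (\ref{decomposition}) gives, with absolute convergence,
\[D(s,\zeta):=\sum_{\gamma\in\cO_1}|\gamma|^{-s}\Vert[\gamma]\Vert^\zeta f(y_\gamma)
=E_{s,\zeta}\Bigl(\sum_{n\geq0}\cL^n_{s,\zeta}f\Bigr).\]
Here $E_{s,\zeta}$ is the functional defined by the same sum over all exceptional curves. As $c\leq\Vert[\gamma]\Vert\leq C|\gamma|$, Proposition \ref{alphabet}(5) shows that $E_{s,\zeta}$ is holomorphic near $\Lambda$.

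By Lemma \ref{spectrum}, $D$ extends holomorphically to a neighborhood of each point of $\Lambda$ other than $(\beta,z)$. Near $(\beta,z)$ it differs from $A(\zeta)/(s-\tilde\beta(\zeta))$ by a holomorphic function, where $A$ is holomorphic and
\[A(z)=\mu(f):=\bar r^{-1}E_{\beta,z}(\varphi)\int\frac f\varphi\,d\nu.\]
By Lemma \ref{chart}, $\cO_1$ is not empty, so $E_{\beta,z}(\varphi)>0$. The support of $\nu$ is invariant, and Proposition \ref{alphabet}(4) gives the claim about hyperplanes.

Let $\mathcal S$ be the space of functions $f_1(u)=\int\hat f_1(\xi)e^{-i\xi u}d\xi$ with $\hat f_1$ smooth and compactly supported. It contains a strictly positive function $f_0$. For $f_1\in\mathcal S$ put
\[U_t(\eta)=\sum_{\gamma\in\cO_1}\omega(\gamma)\Vert[\gamma]\Vert^{i\eta}f(y_\gamma)f_1(\log|\gamma|-t).\]
With an extra factor $|\gamma|^{-\vartheta}$, where $\vartheta>0$, this sum equals
\[\int\hat f_1(\xi)e^{i\xi t}D(\beta+\vartheta+i\xi,z+i\eta)\,d\xi.\]

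Put $\Delta=\beta-\tilde\beta(z+i\eta)$. By Lemma \ref{variance} there is $\eta_0>0$ with $\Re\Delta\geq c\eta^2$ for $|\eta|\leq\eta_0$. In this range subtract the polar part from $D$. The rest is holomorphic near the domain of integration, uniformly as $\vartheta\to0$, and integration by parts bounds its contribution by $O(1/t)$. Letting $\vartheta\to0$ we obtain
\[U_t(\eta)=A(z+i\eta)\int_0^\infty e^{-\Delta u}f_1(u-t)\,du+O(1/t).\]
To justify the limit, first take $f_1=f_0$, $\eta=0$ and $f=1$ on $Y_1$, and use monotone convergence. This shows that the $\omega$-weight of $\{t\leq\log|\gamma|\leq t+1\}$ is bounded. Dominated convergence then applies in general.

For $u\geq t/2$ we have $|e^{-\Delta u}-e^{-\Delta t}|\leq C|\eta||u-t|e^{-c\eta^2t}$. Since $f_1$ decreases rapidly, it follows that
\begin{equation}\label{renewal}
U_t(\eta)=\mu(f)\,e^{-\Delta t}\int f_1+O\bigl(|\eta|e^{-c\eta^2t}+1/t\bigr)
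\qquad(|\eta|\leq\eta_0).
\end{equation}
On bounded subsets of $\{|\eta|\geq\eta_0\}$ there is no pole, and $U_t(\eta)=O(1/t)$.

The case $\eta=0$ is the first estimate for $F=f_1\otimes f$. For $F=f_1\otimes f_2\otimes f$ with $f_2\in\mathcal S$, the left side of the second estimate is
\[\sqrt t\int\hat f_2(\eta)e^{i\eta r}U_t(-\eta)\,d\eta.\]
The error terms contribute $O(t^{-1/2})$. In the main term of (\ref{renewal}) substitute $\eta=\xi/\sqrt t$. By Taylor expansion and dominated convergence, the result is
\[\mu(f)\Bigl(\int f_1\Bigr)\hat f_2(0)\int
e^{i\xi(r-\tilde\beta'(z)t)/\sqrt t-\tilde\beta''(z)\xi^2/2}\,d\xi+o(1),\]
uniformly in $r$. Since $2\pi\hat f_2(0)=\int f_2$, this is the required expression.

We pass to compact supports as in Chapter 10 of \cite{Br68}. Take $f\geq0$ and any sequence $(t_n,r_n)$ with $t_n\to\infty$ along which $\mathcal G$ converges. The sums define positive measures on $\R^2$, which we multiply by $f_0\otimes f_0$. As $\mathcal S$ is stable under multiplication by characters, their Fourier transforms converge. By L\'evy's theorem the measures converge weakly. Dividing by $f_0\otimes f_0$ and using the density of $C^\epsilon$ gives the second estimate. The first follows in the same way.
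\end{proof}

\subsection{Moments and deviations}

For a function on $\PH$, its value at $[\gamma]$ means its value at the line through $[\gamma]$.

\begin{theorem}\label{general}
There is a finite measure $m_z$ on $\PH$, not concentrated on a hyperplane, with the following properties. If $f$ is continuous on $\PH$, then
\begin{equation}\label{total}
L^{-\beta}\sum_{\gamma\in\cO(L)}\Vert[\gamma]\Vert^zf([\gamma])\to m_z(f).
\end{equation}
If $F$ is continuous with compact support on $\R\times\PH$, then uniformly in $r$,
\begin{equation}\label{window}
\frac{\sqrt{\log L}}{L^{\beta}}\sum_{\gamma\in\cO(L)}\Vert[\gamma]\Vert^z
F(\log\Vert[\gamma]\Vert-r,[\gamma])=\mathcal G(\log L,r)\int F\,du\,dm_z+o(1).
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemma \ref{chart} to $\tau_1$. We get finitely many $u_n\in\Mod$ and continuous functions $\chi_n\geq0$ on projective currents, supported in $u_nU$, whose sum is $1$ near $\PML$. Up to finitely many terms, a sum over $\cO$ is then a sum over the curves $u_n\gamma$ with $\gamma\in\cO_1$, weighted by $\chi_n(u_n\gamma)$. By the same lemma, as $|\gamma|\to\infty$,
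\[\chi_n(u_n\gamma)=\chi_n(u_nx_\gamma)+o(1),\qquad
\ell(u_n\gamma)=|\gamma|\bigl(\ell(u_nx_\gamma)+o(1)\bigr).\]

Put $t=\log L$. After these replacements, the sums are those of Proposition \ref{onechart}, for test functions which depend on $u=\log|\gamma|-t$ through the factor
\[e^{\beta u}\,{\bf 1}\{u+\log\ell(u_nx)\leq0\}.\]
Its discontinuities form a null set for $du\,d\mu$. So on $\{u\geq-K\}$ we can approximate from above and below by continuous functions, and this also absorbs the terms $o(1)$.

By Proposition \ref{onechart}, the $\omega$-weight of $\{t'\leq\log|\gamma|\leq t'+1\}$ is bounded for $t'\geq0$. It is at most $C(1+t')^{-1/2}$ if in addition $\log\Vert[\gamma]\Vert$ is confined to an interval of length $1$. Hence the range $u<-K$ contributes $O(\sum_{j\geq K}j\,e^{-\beta j})$ to the left sides of (\ref{total}) and (\ref{window}). Letting $K\to\infty$ proves both formulas, with
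\[m_z(f)=\frac1\beta\sum_n\int\chi_n(u_nx)\,\ell(u_nx)^{-\beta}\,
\Vert(u_n)_*v\Vert^zf((u_n)_*v)\,d\mu(x,v).\]
Since $\cO\supset\cO_1$, the measure $m_z$ dominates a positive multiple of the projection of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Put $\beta(z)=\beta$, and apply (\ref{total}) to $f(v)=N(v)^z$ for unit vectors $v$. The constant $c_z=m_z(f)$ is positive because $m_z$ is not concentrated on the kernel of $N$. The number $\beta$ was defined without reference to $\cO$, $\ell$ or $N$, and (\ref{total}) shows that it does not depend on the alphabet. By Lemma \ref{root}, $\beta(0)=h$ and $\beta(z)>h-1+z$.

For $z'\geq0$ close to $z$, the operator $\cL_{\tilde\beta(z'),z'}$ fixes a positive function close to $\varphi$. So $\tilde\beta(z')$ satisfies the conclusion of Lemma \ref{root} for $z'$ and the same alphabet, and $\tilde\beta(z')=\beta(z')$. Thus $\beta$ is real analytic, and Lemma \ref{variance} gives $\beta''>0$ and $\beta'(0)>0$. Finally, $\Vert[\gamma]\Vert\leq C\ell(\gamma)$ implies $\beta(z)\leq h+z$ for all $z$. By strict convexity the inequality is strict for $z>0$.
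\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $z=0$ and $r=\log X$. Let $F(u,v)$ be the indicator of the set $\{0\leq u+\log N(v)\leq\log K\}$. This set is compact, and its boundary is null for $du\,dm_0$. So (\ref{window}) applies, with $\int F\,du\,dm_0=m_0(1)\log K$. Divide by $\#\cO(L)\sim m_0(1)L^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deviations}]
Take $r=\alpha\log L$ and $F(u,v)=e^{-zu}{\bf 1}\{e^uN(v)\geq1\}$. The sum in (\ref{window}) is then $L^{z\alpha}$ times the number we want. The function $F$ vanishes for $u<-C$, is at most $e^{-zu}$, and is continuous off a null set. By the uniformity in $r$, the range $j\leq u\leq j+1$ contributes at most $Ce^{-zj}$ to the left side of (\ref{window}). Hence (\ref{window}) holds for $F$. It remains to note that $\int F\,du\,dm_z=c_z/z$ and $\mathcal G(\log L,r)=(2\pi\beta''(z))^{-1/2}$.
\end{proof}

\begin{thebibliography}{MMY05}

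\bibitem[A11]{A11} I.~Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011).

\bibitem[AF22]{AF22} H.~Al-Saqban, G.~Forni, \emph{A central limit theorem for the Kontsevich--Zorich cocycle}, arXiv:2207.11760.

\bibitem[AHF24]{AHF24} F.~Arana-Herrera, G.~Forni, \emph{From limit theorems to mixing limit theorems}, arXiv:2405.16825.

\bibitem[AHH]{AHH} F.~Arana-Herrera, P.~Honaryar, \emph{Closed geodesics on surfaces: topology, geometry, arithmetic}, preprint.

\bibitem[AGY06]{AGY06} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[AR12]{AR12} A.~Avila, M.~J.~Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. 87 (2012).

\bibitem[AV07]{AV07} A.~Avila, M.~Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).

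\bibitem[BL98]{BL98} M.~Babillot, F.~Ledrappier, \emph{Lalley's theorem on periodic orbits of hyperbolic flows}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[BV05]{BV05} V.~Baladi, B.~Vall\'ee, \emph{Euclidean algorithms are Gaussian}, J. Number Theory 110 (2005).

\bibitem[BQ16]{BQ16} Y.~Benoist, J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BM18]{BM18} J.~Bochi, I.~Morris, \emph{Equilibrium states of generalised singular value potentials and applications to affine iterated function systems}, Geom. Funct. Anal. 28 (2018).

\bibitem[Bo88]{Bo88} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[Br68]{Br68} L.~Breiman, \emph{Probability}, Addison-Wesley, 1968.

\bibitem[DOP00]{DOP00} F.~Dal'bo, J.-P.~Otal, M.~Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

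\bibitem[ES22]{ES22} V.~Erlandsson, J.~Souto, \emph{Mirzakhani's curve counting and geodesic currents}, Birkh\"auser, 2022.

\bibitem[FLP79]{FLP79} A.~Fathi, F.~Laudenbach, V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FK83]{FK83} H.~Furstenberg, Y.~Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem[GL16]{GL16} Y.~Guivarc'h, \'E.~Le Page, \emph{Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).

\bibitem[H11]{H11} U.~Hamenst\"adt, \emph{Symbolic dynamics for the Teichm\"uller flow}, arXiv:1112.6107, version of April 2025.

\bibitem[He93]{He93} H.~Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem[K85]{K85} S.~Kerckhoff, \emph{Simplicial systems for interval exchange maps and measured foliations}, Ergodic Theory Dynam. Systems 5 (1985).

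\bibitem[L89a]{L89a} S.~Lalley, \emph{Closed geodesics in homology classes on surfaces of variable negative curvature}, Duke Math. J. 58 (1989).

\bibitem[L89b]{L89b} S.~Lalley, \emph{Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits}, Acta Math. 163 (1989).

\bibitem[LP82]{LP82} \'E.~Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. 928, Springer, 1982.

\bibitem[MMY05]{MMY05} S.~Marmi, P.~Moussa, J.-C.~Yoccoz, \emph{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005).

\bibitem[MP89]{MP89} J.~McCarthy, A.~Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem[M08]{M08} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

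\bibitem[M16]{M16} M.~Mirzakhani, \emph{Counting mapping class group orbits on hyperbolic surfaces}, arXiv:1601.03342.

\bibitem[O90]{O90} J.-P.~Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[P26]{P26} I.~M.~Patsankov, \emph{Lengths of simple closed geodesics on hyperbolic surfaces in prescribed homology classes}, arXiv:2606.24836.

\bibitem[PH92]{PH92} R.~Penner, J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, Princeton University Press, 1992.

\bibitem[PS87]{PS87} R.~Phillips, P.~Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987).

\bibitem[S04]{S04} R.~Sharp, \emph{A local limit theorem for closed geodesics and homology}, Trans. Amer. Math. Soc. 356 (2004).

\end{thebibliography}

\end{document}
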